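\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,paralist,xspace,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{fact}{Fact}[section]

\newcommand{\eps}{\epsilon}
\newcommand{\GST}{\ensuremath{\mathsf{GST}}\xspace}
\newcommand{\TSPN}{\ensuremath{\mathsf{TSPN}}\xspace}
\newcommand{\OPT}{\ensuremath{\mathsf{OPT}}\xspace}
\newcommand{\ALG}{\ensuremath{\mathsf{ALG}}\xspace}
\newcommand{\MST}{\mathsf{MST}}
\newcommand{\Diam}{\mathsf{Diam}}
\newcommand{\odd}{\mathsf{odd}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
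\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}

\title{The Approximability of Group Steiner Tree and\\ TSP with Neighborhoods in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n$ regions in the Euclidean plane, we look for a shortest tree or tour that meets all of them. We nearly determine the best possible approximation ratio in each of the three basic cases.

(1) For \emph{connected} regions, an $O(\log n)$-approximation has been known since [SoCG 1995: Mata and Mitchell], and a long-standing question asks for a constant ratio. We show that every constant ratio is NP-hard. We also give a polynomial-time $O(\log n/\log\log n)$-approximation, and prove that it is optimal up to a factor $(\log\log\log n)^{O(1)}$ unless NP has subexponential-time algorithms.

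(2) For \emph{disjoint connected} regions of arbitrary sizes and shapes, we give a quasi-polynomial-time approximation scheme. Earlier schemes restrict the shapes, and the general case had a constant ratio [SoCG 2010: Mitchell].

(3) For \emph{arbitrary} regions, we prove hardness $\log^{2-\eps} n$, as in general metrics. Thus, in contrast to the Steiner Forest Problem [FOCS 2016: Chan, Hu and Jiang], low dimension alone does not make these problems easy.
\end{abstract}

\section{Introduction}

We study the Group Steiner Tree Problem (\GST) and the Traveling Salesman Problem with Neighborhoods (\TSPN) in the Euclidean plane. An instance is a collection $\cR$ of $n$ \emph{regions}, also called groups or neighborhoods. Each region is a finite union of points, segments and closed triangles with rational coordinates. In \GST we want a shortest connected network that meets every region, and in \TSPN a shortest closed tour that does so.

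\subsection{Problem Background}

\head{Connecting Points in Low Dimension.}
When the terminals are single points, low dimension leads to polynomial-time approximation schemes (PTAS's). Arora~\cite{Aro98} showed this for TSP and Steiner tree in Euclidean space. For doubling metrics, it was shown for TSP by Bartal, Gottlieb and Krauthgamer~\cite{BGK12} and for Steiner forest by Chan, Hu and Jiang~\cite{CHJ16}. The latter problem now has a near-linear time scheme~\cite{BG21}. The question behind~\cite{CHJ16} is whether such results come from the dimension itself or from special properties of the plane. We answer this question for the group problems.

\head{Connected Regions.}
The study of \TSPN goes back to Arkin and Hassin~\cite{AH94}. Mata and Mitchell~\cite{MM95} gave an $O(\log n)$-approximation for connected polygons, and later algorithms have the same ratio~\cite{GL99,EFS09}. Constant ratios are known for connected regions of comparable diameters~\cite{DM03} and for disjoint connected regions~\cite{Mit10}. Whether all connected regions admit a constant ratio has been a central question in this line of work. The best lower bound known to us is $2-\eps$, due to Safra and Schwartz~\cite{SS06}.

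\head{Approximation Schemes.}
Mitchell~\cite{Mit07} gave a PTAS for disjoint fat regions. For fat, weakly disjoint regions in doubling metrics, a quasi-polynomial-time scheme (QPTAS)~\cite{CE11} was followed by a PTAS~\cite{CJ16}. Much less is known without fatness: even parallel segments of similar lengths were handled only recently~\cite{GS25}. In planar graphs there is a PTAS when every group is a face~\cite{BDHM16}, but a solution cannot pass through a face as it can through a region.

\head{Arbitrary Groups.}
In general metrics, \GST is hard to approximate within $\log^{2-\eps} n$~\cite{HK03}, and ratio $O(\log^2 n)$ is achievable in quasi-polynomial time~\cite{CP05}. The hard instances are trees of large degree and large doubling dimension. In the plane, every constant ratio is known to be NP-hard~\cite{SS06}.

\subsection{Our Contribution and Techniques}

Each of the following theorems holds for both \GST and \TSPN.

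\begin{theorem}[Hardness for Connected Regions]\label{thm:hard}
Consider instances in which every region is a simple rectilinear polygon.
\begin{compactitem}
\item[(a)] Approximation within any constant ratio is NP-hard.
\item[(b)] For fixed $\eps>0$, no quasi-polynomial-time algorithm has ratio $\log^{1-\eps} n$, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\polylog n})$.
\item[(c)] For some constant $C$, no quasi-polynomial-time algorithm has ratio
$\frac{\log n}{\log\log n\,(\log\log\log n)^{C}}$, unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{n^{o(1)}})$.
\end{compactitem}
\end{theorem}

\begin{theorem}[Algorithm for Connected Regions]\label{thm:alg}
For connected regions, there is a deterministic polynomial-time $O(\frac{\log n}{\log\log n})$-approximation.
\end{theorem}

\begin{theorem}[QPTAS for Disjoint Regions]\label{thm:qptas}
For pairwise disjoint connected regions and $0<\eps<1$, a $(1+\eps)$-approximation can be computed deterministically in time $\exp(O(\eps^{-2}\log^4\frac n\eps))$ times a polynomial in the input size.
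\end{theorem}

\begin{theorem}[Hardness for Arbitrary Groups]\label{thm:groups}
Consider instances in which every region is a finite set of points in the plane. For fixed $\eps>0$, no quasi-polynomial-time algorithm has ratio $\log^{2-\eps} n$, unless $\mathsf{NP}\subseteq\mathsf{ZTIME}(2^{\polylog n})$. The same holds for pairwise disjoint connected regions in $\mathbb R^3$.
\end{theorem}

Under these assumptions, the best ratios in quasi-polynomial time for disjoint connected, connected and arbitrary regions are therefore
\[
1+\eps,\qquad (\log n)^{1\pm o(1)},\qquad (\log n)^{2\pm o(1)}.
\]
(The last upper bound is that of~\cite{CP05}, applied to finite groups.) The first two bounds fail already in $\mathbb R^3$, so they are due to the topology of the plane and have no analogue in general doubling metrics. We do not obtain a PTAS for disjoint regions, and the triply logarithmic gap between Theorems~\ref{thm:hard} and~\ref{thm:alg} remains.

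\head{Challenge 1: A single distance scale is never very hard.}
Connected regions of diameter about $r$ can all be hit by laying a grid of spacing about $r$ along the solution. This costs only a constant factor, whatever covering problem the regions encode.

\head{Our Solution: Layers Sharing a Backbone.}
We place $q$ layers of covering instances at geometrically shrinking scales along one unit segment. A good solution pays for the segment once, and pays $1/q$ per layer. The grid strategy has to pay $\Omega(1)$ in every layer. Layers along a segment also appear in the lower bound of Alon and Azar for online Steiner trees~\cite{AA93}. Starting from hypergraph covering follows~\cite{SS06}.

\head{Challenge 2: The covering problem needs a gap in density.}
We need hitting set instances whose optimum uses either a $1/q$ fraction or nearly a constant fraction of the ground set. For constant $q$ they are known~\cite{DGKR05}. A nearly tight bound needs large $q$, a small ground set, and only about $2^q$ sets.

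\head{Our Solution: Fingerprints.}
The elements of our ground set are hash values of the symbols of a PCP. Even a fairly dense set of hash values is consistent with only a short list of symbols. From such lists we decode a proof as in Lund and Yannakakis~\cite{LY94}.

\head{Challenge 3: Many skinny regions can cross a cut.}
A divide and conquer algorithm must decide which side serves each crossing region. Earlier schemes use fatness to charge these regions to the length of the solution.

\head{Our Solution: Separating the Cells of the Solution.}
We choose a grid in which the unknown solution meets about $m=\polylog n$ cells. These cells and the parts of the regions outside them form a planar graph. After we buy the boundaries of $O(\sqrt m)$ cells, no unserved region meets both sides. Guessing a separator of the optimum is the method of Adamaszek and Wiese~\cite{AW13} (see also~\cite{MRR15}). Here we guess only cells, so a separating curve, which could be long and complicated, never has to be described.

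\head{Challenge 4: The plane has no room for a tree of large degree.}
The hard trees of~\cite{HK03} do not embed with small distortion.

\head{Our Solution: Embedding Many Small Copies.}
We interleave polynomially many small copies of the instance, so that one horizontal segment serves the same node in many copies. Distances are badly distorted, but the optimum is preserved up to a constant.

\section{Preliminaries}

A \emph{network} $F$ is a finite multiset of segments, which we also view as a subset of the plane. A single point counts as a connected network. Unions of networks keep multiplicities. We write $w(F)$ for the total length, and $\odd(F)$ for the set of points at which an odd number of segments end. Subdividing segments changes neither.

A solution to \GST is a connected network that meets all regions. By Euler's theorem, a solution to \TSPN is such a network with $\odd(F)=\emptyset$. Doubling shows that the two optima differ by a factor of at most $2$, so we distinguish the problems only in Section~\ref{sec:qptas}. As usual, algorithms compare lengths after rounding to polynomially many bits.

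\begin{fact}[Counting Cells]\label{fact:cells}
A connected network of length $\ell$ meets at most $8\ell/s+4$ closed cells of a square grid of spacing $s$.
\end{fact}
\begin{proof}
Traverse it by a walk of length at most $2\ell$. Cut the walk into $\lfloor 2\ell/s\rfloor+1$ parts shorter than $s$. Each part meets at most four cells.
\end{proof}

\begin{fact}[Fixing Parities]\label{fact:join}
Suppose a finite subset $O$ of a network $W$ has an even number of points in every component of $W$. Then one can efficiently find a network $J\subseteq W$ with $\odd(J)=O$ and $w(J)\le w(W)$.
\end{fact}
\begin{proof}
Pair up the points of $O$ by paths in $W$, and add the paths modulo $2$.
\end{proof}

\head{Constraint Satisfaction.}
A CSP of arity $t$ over an alphabet $\Sigma$ is a list of constraints, each on at most $t$ variables that take values in $\Sigma$. Its \emph{value} is the largest fraction of constraints satisfied by one assignment. A reduction from 3SAT has \emph{soundness} $\delta$ if it maps satisfiable formulas to value $1$ and all others to value at most $\delta$.

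\begin{fact}[PCP Theorems]\label{fact:pcp}
There are polynomial-time reductions from 3SAT formulas of size $v$ with the following parameters.
\begin{compactitem}
\item[(a)] \emph{\cite{ALMSS98,Raz98}} For every fixed $\delta>0$: arity $2$, constant alphabet size, and soundness $\delta$.
\item[(b)] \emph{\cite{DHK15}} For some constants $c>0$ and $c'\ge1$: arity at most $(\log\log v)^{c'}$, alphabet size at most $v$, and soundness $v^{-c}$. The constraints are given by polynomial-time predicates.
\end{compactitem}
\end{fact}

\subsection{Paper Organization}

Sections~\ref{sec:hard} and~\ref{sec:alg} prove the lower and upper bounds for connected regions. Section~\ref{sec:qptas} gives the QPTAS, and Section~\ref{sec:groups} treats arbitrary groups. The four sections can be read independently.

\section{Hardness for Connected Regions}\label{sec:hard}

A \emph{hitting set} of a family $\cE$ of subsets of $[M]$ is a subset of $[M]$ that meets every member of $\cE$. We first turn a gap in the density of hitting sets into a gap in length. We then construct families with such a gap.

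\subsection{Layers Sharing a Backbone}

\begin{lemma}[From Density to Length]\label{lem:comb}
Given a nonempty family $\cE$ on $[M]$ and an integer $q\ge1$, one can construct in time $\poly((8M)^q|\cE|)$ a collection of simple rectilinear polygons such that the following hold for \GST.
\begin{compactitem}
\item[(i)] If $\cE$ has a hitting set of size at most $M/q$, then $\OPT\le2$.
\item[(ii)] If every hitting set has size at least $\psi M$, where $0<\psi\le1$, then $\OPT\ge q\psi/8$.
\end{compactitem}
\end{lemma}

\begin{proof}
For each layer $j\in[q]$, let $b_j:=(8M)^{1-j}$ and $h_j:=b_j/M$. Divide $[0,1]$ into $1/b_j$ \emph{blocks} of length $b_j$. A block $[a,a+b_j]$ has the \emph{head} $[a,a+b_j]\times[b_j,2b_j]$ and the $M$ \emph{teeth}
\[
[a+(i-1)h_j,\ a+(i-\tfrac12)h_j]\times[h_j,b_j],\qquad i\in[M].
\]
For each layer, each block and each $E\in\cE$, create a comb-shaped region consisting of the head and the teeth with $i\in E$. Add one more region $[0,1]\times[-1,0]$.

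\head{Completeness.}
Let $S$ be a hitting set with $|S|\le M/q$. Take the segment $[0,1]\times\{0\}$. In each block of each layer $j$, join it to every tooth $i\in S$ by a vertical segment of length $h_j$. All regions are met. Each layer costs $|S|h_j/b_j\le1/q$, so the total is at most $2$.

\head{Soundness.}
Let $F$ be a solution. It is connected and has a point with $y\le0$. Hence, if $p\in F$ has height at least $r$, the open disk of radius $r$ around $p$ contains length at least $r$ of $F$.

Fix a block $[a,a+b_j]$ of layer $j$. If $F$ meets its head, then a disk of radius $b_j/2$ around a meeting point contains length at least $b_j/2$. Otherwise, the teeth met by $F$ form a hitting set. Choose a point of $F$ in each of them. The open disks of radius $h_j/4$ around these points are disjoint, and together contain length at least $\psi Mh_j/4$. In both cases, $F$ has length at least $\psi b_j/4$ in the rectangle
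\[
(a-b_j/2,\ a+3b_j/2)\times(h_j/2,\ 3b_j).
\]
Every point lies in at most two such rectangles of layer $j$. Summing over the blocks, $F$ has length at least $\psi/8$ in the strip $h_j/2<y<3b_j$. These $q$ strips are disjoint because $3b_{j+1}=3h_j/8$.
\end{proof}

Every region above contains a square whose side is at least a third of the diameter of the region. So fatness in this sense does not help once regions may overlap.

\subsection{Hitting Sets with a Density Gap}

\begin{lemma}[Fingerprint Reduction]\label{lem:finger}
Let $q$ be a positive multiple of $4$. Consider a CSP with $m$ constraints of arity $t$ over $\Sigma$, and let $\kappa:=\lceil t\log_2|\Sigma|\rceil+1$. One can construct a family $\cE$ on $M\le mt\cdot\poly(|\Sigma|,q)$ elements, in time polynomial in the size of the CSP and in $(M2^q)^{t\kappa}$, such that the following hold.
\begin{compactitem}
\item[(i)] If the CSP has value $1$, then $\cE$ has a hitting set of size $M/q$.
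\item[(ii)] If the CSP has value at most $q^{-t}$, then every hitting set has size at least $M/(32t)$.
\end{compactitem}
\end{lemma}

\begin{proof}
Let $\cH$ be a universal family of $\poly(|\Sigma|,q)$ functions from $\Sigma$ to $[q]$~\cite{CW79}. That is, two distinct symbols collide under a random $h\in\cH$ with probability at most $1/q$.

Let $\deg(z)$ be the number of constraints containing the variable $z$. The \emph{rows} of $z$ are the triples $(z,i,h)$ with $i\in[\deg(z)]$ and $h\in\cH$. Every row has its own $q$ elements, numbered by $[q]$. Thus $M=q|\cH|\sum_z\deg(z)$, where $\sum_z\deg(z)\le mt$. The \emph{fingerprint} of $a\in\Sigma$ in the row $(z,i,h)$ is its element number $h(a)$.

For each constraint, consider every way to select $\kappa$ rows, with repetition, for each of its variables. Let $U$ be the set of elements in the selected rows. Put a set $E\subseteq U$ into $\cE$ if it has the following property:
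\begin{quote}
For every satisfying assignment $\alpha$ of the constraint, there are a variable $z$ of the constraint and a selected row of $z$ in which the fingerprint of $\alpha(z)$ belongs to $E$.
\end{quote}
This examines at most $m\,M^{t\kappa}2^{t\kappa q}$ sets.

\head{Completeness.}
Fix an assignment that satisfies all constraints. From each row, take the fingerprint of the value of its variable. These $M/q$ elements meet every $E\in\cE$ by definition.

\head{Soundness.}
Suppose $S$ is a hitting set with $|S|<M/(32t)$. Let $L_z$ be the set of symbols whose fingerprints lie in $S$ in at least half of the rows of $z$.

We first show that every constraint has a satisfying assignment $\alpha$ with $\alpha(z)\in L_z$ for all its variables. If not, select $\kappa$ independent random rows for each variable. Every satisfying $\alpha$ has a variable $z$ with $\alpha(z)\notin L_z$, and the $\kappa$ selected fingerprints of $\alpha(z)$ all lie in $S$ with probability less than $2^{-\kappa}$. There are at most $|\Sigma|^t<2^\kappa$ assignments. So for some selection $U\setminus S\in\cE$, which is impossible.

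Call $z$ \emph{light} if $S$ contains less than a $\frac1{16}$ fraction of the elements in its rows. We claim that a light $z$ has $|L_z|<q/4$. Otherwise, fix $q/4$ symbols of $L_z$ and take a random row of $z$. For each of these symbols, with probability at least $\frac12-\frac14$, its fingerprint lies in $S$ and differs from those of the other fixed symbols. The row then contains at least $q/16$ elements of $S$ in expectation, so $z$ is not light.

The variables that are not light have total degree at most $16|S|/(q|\cH|)<m/2$. Hence more than half of the constraints contain only light variables. Give each variable an independent random value from its list. Each such constraint is satisfied with probability at least $\min\{1,4/q\}^t$. In fact $q>4$ here, since the lists of light variables are nonempty. So the CSP has value at least $\frac12(4/q)^t>q^{-t}$.
\end{proof}

\subsection{Substituting Parameters}

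\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Compose Lemmas~\ref{lem:finger} and~\ref{lem:comb}, with the same $q$. If the soundness is at most $q^{-t}$, the optima in the two cases differ by a factor $\Omega(q/t)$.

For (a), use Fact~\ref{fact:pcp}(a) with an arbitrarily large constant $q$. Then $t$ and $\kappa$ are constants, and the reduction takes polynomial time.

For the other parts, use Fact~\ref{fact:pcp}(b) with $t:=\lceil(\log\log v)^{c'}\rceil$ and $\log v\le q\le v^{c/t}$. Now $\log M=O(\log v)$ and $\kappa=O(t\log v)$. The time and the size of the reduction are therefore at most $\exp(O(qt^2\log v))$. By repeating a region, we may assume that
\[
\log n=\Theta(qt^2\log v).
\]

For (b), take $q=\Theta((\log v)^{A})$ with a constant $A>3/\eps$. For large $v$, we have $\log n\le(\log v)^{A+2}$, and the gap exceeds $(\log v)^{A-1}>\log^{1-\eps}n$. Time quasi-polynomial in $n$ is quasi-polynomial in $v$.

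For (c), take $q=4\lfloor v^{c/t}/4\rfloor$. Then $\log\log n=\Theta(\frac{\log v}{t})$, so $\frac{\log n}{\log\log n}=\Theta(qt^3)$, and the gap is $\Omega(t^{-4}\frac{\log n}{\log\log n})$. Moreover, $\log\log\log n=\Theta(\log\log v)$, so $t=(\log\log\log n)^{O(1)}$. Since $\log n=v^{o(1)}$, time quasi-polynomial in $n$ is $2^{v^{o(1)}}$.
\end{proof}

\section{An Algorithm for Connected Regions}\label{sec:alg}

As in~\cite{MM95}, we subdivide a bounding square. We use the fact that a connected region meeting a closed square either meets its boundary or lies in its interior. The improvement comes from treating $\Theta(\log\log n)$ distance scales at once by exhaustive search.

\head{Locating the Instance.}
Compute a smallest axis-parallel square $S$ that meets all regions, and let $\sigma\le\OPT$ be its side. This takes polynomial time. Indeed, once a triangle, segment or point of each region is fixed, the task is a linear program in three variables, so it suffices to try all triples of possible constraints.

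If no region lies in the interior of $S$, then $\partial S$ is a $4$-approximation. Otherwise, every solution meets $S$, and $\OPT\le n\sigma$. By trying the values $2^i\sigma$, we may assume that we know $\Lambda\in[\OPT,2\,\OPT]$. The square $B$ of side $4\Lambda$ concentric with $S$ then contains an optimal solution.

\head{Dynamic Program.}
Let $\beta:=\max\{2,\lfloor\sqrt{\log_2n}\rfloor\}$. Divide $B$ recursively into $\beta\times\beta$ closed child squares, down to depth $H:=\lceil\log_\beta n\rceil$. Let $\cR(C)$ be the set of regions in the interior of a square $C$. We compute a network $F(C)$ such that $F(C)\cup\partial C$ is connected and meets all of $\cR(C)$.
\begin{compactitem}
\item[1.] If $\cR(C)=\emptyset$, then $F(C)$ is empty.
\item[2.] If $C$ has depth $H$, join each region in $\cR(C)$ to $\partial C$ by a horizontal segment.
\item[3.] Otherwise, consider all sets $\cA$ of children such that every region in $\cR(C)$ meets a square of $\cA$, and $\partial C\cup\bigcup_{C'\in\cA}\partial C'$ is connected. Let $F(C)$ be the cheapest of the networks $\bigcup_{C'\in\cA}(\partial C'\cup F(C'))$.
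\end{compactitem}
The output is $\partial B\cup F(B)$.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Feasibility follows by induction from the fact above. At each depth at most $n$ squares have $\cR(C)\ne\emptyset$, and for each we try $2^{\beta^2}=O(n)$ sets. So the running time is polynomial.

Let $F^*$ be an optimal solution together with a segment joining it to $\partial B$. Its length is $O(\Lambda)$. In Step 3, the children that meet $F^*$ are a valid choice of $\cA$. They meet every region in $\cR(C)$. Moreover, from each of them we can follow $F^*$ to $\partial C$, and consecutive children on the way have intersecting boundaries.

With this choice, Fact~\ref{fact:cells} bounds the boundaries of the squares of side $s$ by $4s(8w(F^*)/s+4)=O(\Lambda)$. Step 2 costs at most $n\cdot4\Lambda/\beta^H\le4\Lambda$ in total. Hence the output has length $O(H\Lambda)=O(\frac{\log n}{\log\log n})\cdot\OPT$.
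\end{proof}

\section{A QPTAS for Disjoint Regions}\label{sec:qptas}

In this section the regions are connected and pairwise disjoint, and $n\ge2$. We treat the two problems together. For \GST, all conditions and steps concerning parity are omitted.

\subsection{Rescaling and Sub-Instances}

\begin{lemma}[Locating an Optimal Solution]\label{lem:locate}
Some optimal solution is within distance $10\,\OPT$ of an input vertex.
\end{lemma}

\begin{proof}
Let $F$ be optimal, and let $o\in F$. Suppose that the disk of radius $10\,\OPT$ around $o$ contains no input vertex. Since $F$ is not contained in any one region, it meets an input edge $e_R\subseteq R$ of each region $R$. These edges give disjoint chords of the disk, all within distance $\OPT$ of $o$. Each side of such a chord has more than a third of the area of the disk. So among any three chords one separates the other two, and the chords are linearly ordered.

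Let $p$ and $p'$ be points of $F$ on the first and the last chord. The segment $pp'$ crosses all the chords, so it is an optimal solution (taken twice for \TSPN). Now translate its supporting line, keeping the part between the first and the last edge. The length of this part changes affinely, so in one direction it does not increase. Since the edges are disjoint, their order along the line does not change. Stop when the line first reaches an endpoint of some $e_R$.
\end{proof}

\head{Rescaling Instance.}
Let $\Delta:=\lceil n/\eps\rceil^5$. By trying polynomially many powers of $2$ as scaling factors, we may assume that $\Delta\le\OPT\le2\Delta$. By Lemma~\ref{lem:locate}, after trying $O(\Delta^2)$ candidates per input vertex, we also know an integer point $z_0$ within distance $1$ of an optimal solution. Set
\[
L:=\lceil\log_{4/3}(4n\Delta)\rceil+1,\qquad m:=\lceil10^5L/\eps\rceil^2.
\]
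For $s\in\{1,2,4,\ldots\}$, an \emph{$s$-cell} is a half-open square $[is,(i+1)s)\times[js,(j+1)s)$ with integers $i,j$. Its \emph{corner} is $(is,js)$.

The recursion produces Steiner forest instances with additional regions to be met.

\begin{definition}[Sub-Instance]
A sub-instance $I=(\cR,Z,\cP,O)$ consists of a set $\cR$ of input regions, a finite set $Z$ of integer points called terminals, a partition $\cP$ of $Z$, and a set $O\subseteq Z$. A network $F$ is \emph{feasible} for $I$ if the set $X:=F\cup Z$ satisfies the following.
\begin{compactitem}
\item[1.] $X$ meets every region in $\cR$.
\item[2.] Every component of $X$ contains a terminal, and each part of $\cP$ lies in one component.
\item[3.] $\odd(F)=O$.
\end{compactitem}
\end{definition}

The root sub-instance has all the regions, the single terminal $z_0$, and $O=\emptyset$. It has a feasible network of length at most $\OPT+2$, and each of its feasible networks solves the original problem.

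\begin{definition}[Split]
A split of $I$ has three disjoint families $\cA,\cB,\cS$ of $s$-cells, for a common $s$, with at most $m$ cells in total and $|\cS|\le5\sqrt m$. Its \emph{wall} $W$ is the network consisting of the four sides of each cell in $\cS$, and $K$ is the set of corners of these cells.

There is a child $I_j=(\cR_j,Z_j,\cP_j,O_j)$ for each $j\in\{A,B\}\cup\cS$. Define
\[
U_A:=\textstyle(\bigcup\cA)\setminus W,\qquad U_B:=(\bigcup\cB)\setminus W,\qquad U_C:=\text{the interior of $C$}\quad(C\in\cS).
\]
For $j\in\{A,B\}$, let $W_j:=W$ and $K_j:=K$. For $C\in\cS$, let $W_C:=\partial C$, and let $K_C$ consist of the corner of $C$. Set $Z_j:=(Z\cap U_j)\cup K_j$.

Regions that meet $W$ are dropped. A region inside $U_C$ goes to $\cR_C$. Any other region goes to $\cR_A$ if it meets a cell of $\cA$, and to $\cR_B$ otherwise. The split also specifies each $\cP_j$ and $O_j$.
\end{definition}

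\subsection{Structural Property}

Two sets are \emph{separated} if neither meets the closure of the other. Apart from Lemma~\ref{lem:locate}, the next lemma is the only place where the regions need to be disjoint.

\begin{lemma}[Separating Cells]\label{lem:sep}
Let $\cC$ be a family of at most $m$ $s$-cells such that every region in $\cR$ meets one of them. Then $\cC$ can be partitioned into $\cA,\cB,\cS$ with $|\cS|\le5\sqrt m$ such that the following hold.
\begin{compactitem}
\item[(i)] The sets $\bigcup\cA$ and $\bigcup\cB$ are separated.
\item[(ii)] Among the regions that avoid the closures of the cells in $\cS$, none meets both of these sets, and each of the two sets meets at most $\frac23|\cR|$.
\end{compactitem}
\end{lemma}

\begin{proof}
The \emph{pieces} of a region $R$ are the components of $R\setminus\bigcup\cC$. The cells and the pieces are pairwise disjoint connected sets. Let $G$ be the graph on them in which two sets are adjacent if they are not separated.

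The graph $G$ is planar. To see this, triangulate a large square so that each cell and piece is a union of relatively open simplices. The incidence graph of the simplices is planar, being the graph of the barycentric subdivision. A union of open simplices is connected exactly when it induces a connected subgraph of this graph. Hence $G$ is a minor of it.

No two pieces are adjacent, because the regions are closed and disjoint. Delete the pieces of degree at most $1$, and replace each piece of degree $2$ by an edge. If $p$ pieces remain, the edge bound for bipartite planar graphs gives $3p\le2(p+|\cC|)$. So the resulting planar graph $G'$ has at most $3m$ vertices.

Let each region put weight $1$ on one cell that it meets. By the theorem of Lipton and Tarjan~\cite{LT79}, we can remove at most $\sqrt{8\cdot3m}\le5\sqrt m$ vertices of $G'$ so that the rest splits into two sides, each of weight at most $\frac23|\cR|$, with no edge between them. Let $\cS$ consist of the removed cells and one neighboring cell of each removed piece. Let $\cA$ and $\cB$ be the remaining cells of the two sides. This gives (i).

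Suppose $R$ avoids the closures of the cells in $\cS$. As $R$ is closed, none of its pieces is adjacent to a cell in $\cS$, so none was removed by the separator. As $R$ is connected, its pieces and the cells that it meets induce a connected subgraph of $G$. These cells are therefore joined by paths of $G'$ that avoid the separator. They all lie on one side, and so does the weight of $R$. This gives (ii).
\end{proof}

\begin{lemma}[Structural Property]\label{lem:struct}
Let $F$ be feasible for $I$, where $|Z|\le m/8$. Suppose that $X=F\cup Z$ meets more than $m$ $1$-cells, and let $D:=\Diam(X)$. Then there are a split of $I$ and feasible networks $F_j$ for its children such that the following hold, where $X_j:=F_j\cup Z_j$.
\begin{compactitem}
\item[(i)] $w(W)\le640\,w(F)/\sqrt m$, and $\sum_jw(F_j)\le w(F)+7w(W)$.
\item[(ii)] Every point of $X_j$ is within distance $6D/\sqrt m$ of $X$, and $|\cR_j|\cdot\Diam(X_j)\le\frac34|\cR|D$.
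\item[(iii)] Given \emph{any} feasible networks $F'_j$ for the children, one can efficiently find a network $J\subseteq W$ with $w(J)\le w(W)$ such that $W\cup J\cup\bigcup_jF'_j$ is feasible for $I$.
\end{compactitem}
\end{lemma}

\begin{proof}
Let $s\ge2$ be the smallest power of $2$ such that the family $\cC$ of $s$-cells meeting $X$ has size at most $m$. Then $X$ meets more than $m$ cells of side $s/2$. It has at most $|Z|$ components, so Fact~\ref{fact:cells} gives $m<16w(F)/s+m/2$. We also have $m<(2D/s+2)^2$. Hence
\begin{equation}\label{eq:s}
s\le32\,w(F)/m\qquad\text{and}\qquad s\le4D/\sqrt m.
\end{equation}
Take $\cA,\cB,\cS$ from Lemma~\ref{lem:sep}. Then $w(W)\le20s\sqrt m$, which gives the first bound in (i).

\head{Constructing the Children.}
For each $C\in\cS$, add to $F$ two copies of a segment from the corner of $C$ to a point of $X\cap C$. This costs at most $w(W)$. The network stays feasible and inside $\bigcup\cC$, and now $K\subseteq X$.

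The sets $U_j$ cover $X\setminus W$, and they are pairwise separated by Lemma~\ref{lem:sep}(i). Subdivide $F$ so that each segment either lies in $W$ or meets $W$ only in endpoints. Apart from such endpoints, a segment of the second kind lies in a single $U_j$. Let $N_j$ be the network of these segments. It meets $W$ only in $W_j$, and its odd points outside $W$ belong to $O\cap U_j$.

Every component of $W_j$ contains a point of $K_j$, and $\odd(W_j)=\emptyset$. So Fact~\ref{fact:join} gives $J_j\subseteq W_j$ such that all odd points of
\[
F_j:=N_j\cup W_j\cup J_j
\]
lie in $Z_j$. Let $O_j:=\odd(F_j)$, and let $\cP_j$ be the partition of $Z_j$ by the components of $X_j$.

The network $F_j$ is feasible. By Lemma~\ref{lem:sep}(ii), a region of $\cR_j$ meets $X$ in a point of $U_j$, and this point belongs to $X_j$. Next, from any point of $N_j$ follow a path in $X$ to a terminal. The path stays in $N_j$ until it reaches $Z_j$ or $W_j$. So every component of $X_j$ contains a point of $Z_j$.

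Since $\sum_jw(W_j)=3w(W)$, the networks $W_j$ and $J_j$ cost at most $6w(W)$. This completes (i).

\head{Progress.}
Every point of $X_j$ is within distance $\sqrt2s\le6D/\sqrt m$ of the original set $X$, by~\eqref{eq:s}. For $j\in\{A,B\}$, this gives $\Diam(X_j)\le\frac98D$, while $|\cR_j|\le\frac23|\cR|$. For $j\in\cS$, we have $\Diam(X_j)\le\sqrt2s\le\frac34D$. This proves (ii).

\head{Combining Solutions.}
Let $F':=W\cup\bigcup_jF'_j$. The set $F'\cup Z$ meets all regions, since the dropped ones meet $W$.

We claim that two points of $Z\cup K$ that are connected in $X$ are also connected in $F'\cup Z$. A path between them consists of subpaths in $W$, and subpaths in a single $N_j$ with both ends in $W_j\cup Z_j$. In a subpath of the second kind, each end is a terminal of $Z_j$ or is joined to one within $W_j$. These two terminals lie in the same part of $\cP_j$, so they are connected in $F'_j\cup Z_j$. The claim follows.

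Thus each part of $\cP$ is connected in $F'\cup Z$, and each point of $K$ is connected to $Z$. Every component of $F'\cup Z$ contains a point of $Z\cup K$, and hence a terminal.

Finally, $\odd(F')=\odd(\bigcup_jF_j)$, and $\bigcup_jF_j$ differs from $F$ only by segments lying in $W$. So the symmetric difference of $\odd(F')$ and $O$ lies in $W$ and has an even number of points in each component. Fact~\ref{fact:join} supplies $J$.
\end{proof}

\subsection{Recursive Algorithm}

A \emph{simple candidate} for $I$ is built from $O(m)$ segments with integer endpoints. Each region of $\cR$ is then joined to the nearest endpoint or terminal by two copies of a shortest segment.

\begin{lemma}[Base Case]\label{lem:base}
Let $F$ be feasible for $I$, where $|Z|\le m/8$. Suppose that $\cR=\emptyset$, or that $X=F\cup Z$ meets at most $m$ $1$-cells. Then some feasible simple candidate has length at most $w(F)+O(m+|\cR|)$, and has its integer endpoints within distance $1$ of $X$.
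\end{lemma}

\begin{proof}
If $\cR=\emptyset$, let $Y:=\emptyset$. Otherwise, let $Y$ contain one point of $X$ from each $1$-cell that $X$ meets. Every region is within distance $\sqrt2$ of $Y$.

View $X$ as a multigraph, with vertices at $Z\cup Y$ and at all intersections. Take a minimal forest $T$ in it that connects the same pairs of $Z\cup Y$ as $X$ does. The forest has $O(m)$ vertices that lie in $Z\cup Y$ or have degree other than $2$. Straighten the paths between them. The edges outside $T$ contain edge-disjoint paths that pair up the symmetric difference of $\odd(T)$ and $O$. Replace each such path by one segment, and discard the remaining edges.

We now have $O(m)$ segments, of total length at most $w(F)$, that satisfy conditions 2 and 3. Rounding every vertex to a nearest integer point preserves these conditions and costs $O(m)$. Each region can then be joined at cost $O(1)$.
\end{proof}

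The algorithm uses only points within distance $6\Delta$ of $z_0$ as integer endpoints, and only cells of side at most $\Delta$ that meet this disk. The procedure $\ALG(I,d)$ starts with the root sub-instance and depth $d=0$.
\begin{compactitem}
\item[1.] If $|Z|>m/8$, report failure. Otherwise, enumerate all simple candidates.
\item[2.] If $d<L$, enumerate all splits. For each split, call $\ALG(I_j,d+1)$ on its children, and combine the results as in Lemma~\ref{lem:struct}(iii) if this is possible.
\item[3.] Return the shortest feasible network found, or report failure if there is none.
\end{compactitem}

\begin{proof}[Proof of Theorem~\ref{thm:qptas}]
Start with a feasible network $F_0$ for the root, with $w(F_0)\le\OPT+2$. Apply Lemma~\ref{lem:struct} recursively, stopping whenever Lemma~\ref{lem:base} applies. We check that \ALG explores the resulting tree.

At an internal node $|\cR|D\ge1$, and at the root $|\cR|D\le4n\Delta$. By Lemma~\ref{lem:struct}(ii), the tree has depth at most $L$. Each split adds at most $5\sqrt m$ terminals to a child, so $|Z|\le1+5L\sqrt m\le m/8$ throughout. Diameters stay below $4\Delta(1+12/\sqrt m)^L\le8\Delta$. Hence all networks stay within distance $4\Delta+48\Delta L/\sqrt m\le5\Delta$ of $z_0$, and $s\le\Delta$ by~\eqref{eq:s}.

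\head{Approximation Ratio.}
By Lemma~\ref{lem:struct}(i), the networks at any one depth have total length at most $(1+4480/\sqrt m)^Lw(F_0)\le2w(F_0)$. So all the walls together have length
\[
\omega\le1280\,L\,w(F_0)/\sqrt m=O(\eps)\cdot\OPT,
\]
and the networks at the leaves have total length at most $w(F_0)+7\omega$.

Nodes at the same depth have disjoint sets of regions. Hence there are at most $nL$ internal nodes and $O(nL\sqrt m)$ leaves. The errors in Lemma~\ref{lem:base} add up to $O(nLm^{3/2})=O(nL^4/\eps^3)=O(\eps\Delta)$. By induction with Lemma~\ref{lem:struct}(iii), the output has length at most
\[
w(F_0)+9\omega+O(\eps\Delta)=(1+O(\eps))\cdot\OPT.
\]
Dividing $\eps$ by a constant gives the stated ratio.

\head{Running Time.}
The children of a split have $O(m)$ terminals in total. So one call enumerates $(m\Delta)^{O(m)}=\exp(O(mL))$ candidates and splits. The recursion has depth $L$, and therefore makes $\exp(O(mL^2))=\exp(O(\eps^{-2}\log^4\frac n\eps))$ calls.
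\end{proof}

\section{Hardness for Arbitrary Groups}\label{sec:groups}

A hierarchically well-separated tree (HST) is a rooted tree in which the edges from a node to its children have equal weights, and weights decrease by at least a fixed constant factor greater than $1$ along each path from the root.

\begin{fact}[Halperin and Krauthgamer~\cite{HK03}]\label{fact:hk}
For fixed $\eps>0$, \GST on HST's with input size $N$ cannot be approximated within $\log^{2-\eps}N$, unless $\mathsf{NP}\subseteq\mathsf{ZTIME}(2^{\polylog n})$. Their proof is a quasi-polynomial reduction, so it also excludes quasi-polynomial-time algorithms.
\end{fact}

In an HST, the distance between distinct nodes is within a constant factor of the weight of the edges just below their lowest common ancestor. These weights define an ultrametric. A required root can be modeled by a singleton group. Up to a constant factor, the task is thus the following: given groups in a finite ultrametric $(V,\rho)$, find a set $Y\subseteq V$ that meets all groups and minimizes the weight $\MST(Y)$ of its minimum spanning tree.

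\begin{lemma}[From Ultrametrics to the Plane]\label{lem:ultra}
There is a polynomial-time reduction that turns an $\alpha$-approximation for \GST with finite groups in the plane into an $O(\alpha)$-approximation for \GST in ultrametrics.
\end{lemma}

\begin{proof}
Assume $\OPT>0$. Guess a point and the diameter of an optimal set, restrict $V$ to the corresponding ball, and rescale. Then $\Diam(V)=1\le\OPT$.

Let $H:=\lceil\log_4|V|\rceil$. Form a tree whose nodes at depth $i\in\{0,\ldots,H\}$ are the classes of the equivalence relation $\rho(x,y)\le4^{-i}$. Let $n_i(Y)$ be the number of classes at depth $i$ that meet $Y$, and let $c(Y):=\sum_{i=0}^H4^{-i}n_i(Y)$. By Kruskal's algorithm, $\MST(Y)$ is the integral over $r>0$ of the number of classes of $Y$ under $\rho\le r$, minus one. Since $|V|4^{-H}\le1$, this gives
\begin{equation}\label{eq:c}
\tfrac34c(Y)-1\le\MST(Y)\le3c(Y).
\end{equation}

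\head{Boxes.}
A node $u$ at depth $i$ is represented by $k_u$ closed square \emph{boxes} of side $4^{-i}/k_u$. The root has the single box $[0,1]^2$.

For a child $u$ of a node $v$, let $g_u$ be the smallest power of $2$ that is at least $|v|/|u|$, and let $k_u:=k_vg_u$. Inside each box of $v$, of side $\sigma$ say, give $u$ a horizontal row of $g_u$ square \emph{slots} of side $\sigma/g_u$. The rows of all children fit on top of each other, because $\sum_u1/g_u\le1$. At the center of each slot, place a box of $u$ whose side is a quarter of that of the slot.

The factors $|v|/|u|$ telescope along a path. Hence $k:=\max_uk_u\le2^H|V|$ is polynomial.

\head{Groups.}
We make $k$ copies of the instance, indexed by $\tau\in[k]$. The root box belongs to all copies. For every child $u$, the copies belonging to a box of its parent are divided equally among the $g_u$ boxes of $u$ inside that box. This is possible because $k_u$ divides $k$. Thus each copy has one box for every node, these boxes are nested like the tree, and each box of $u$ belongs to a $1/k_u$ fraction of the copies.

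Let $p(x,\tau)$ be the center of the box of copy $\tau$ for the leaf that contains $x$. For every group $\Gamma$ and every $\tau$, create the planar group $\{p(x,\tau):x\in\Gamma\}$. Add the singleton group $\{(0,0)\}$.

\head{Completeness.}
Let $Y$ meet all groups. For each node that meets $Y$, draw the boundaries of all its boxes. If it is not the root, also draw the horizontal midlines of all its rows. A midline joins the boxes in its row to the boundary of the enclosing box, and passes through their centers. So the network is connected and meets all planar groups. A node at depth $i$ pays $4\cdot4^{-i}$ for its boundaries and at most as much for its midlines. By~\eqref{eq:c}, the planar optimum is at most $8\min_Yc(Y)=O(\OPT)$.

\head{Soundness.}
Let $F$ be a planar solution. For every $\tau$, the set $Y_\tau:=\{x:p(x,\tau)\in F\}$ meets all groups.

Suppose $F$ meets a box of a node $u$ at depth $i\ge1$. Since $F$ contains the origin, it crosses the open frame between this box and the boundary of its slot. It therefore has length at least $4^{-i}/k_u$ in the frame. All frames are disjoint, so
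\[
w(F)\ \ge\ \sum_{i=1}^H\ \sum_{u\text{ at depth }i}4^{-i}\Pr_\tau[F\text{ meets the box of $u$ in copy }\tau]\ \ge\ \mathbf E_\tau[c(Y_\tau)]-1.
\]
By~\eqref{eq:c}, the best $Y_\tau$ has $\MST(Y_\tau)\le3(w(F)+1)$. If $F$ is an $\alpha$-approximation, this is $O(\alpha)\cdot\OPT$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Lemma~\ref{lem:ultra} produces $n\le\poly(N)$ groups. So ratio $\log^{2-\eps}n$ in the plane would give ratio $O(\log^{2-\eps}N)$ on HST's, contrary to Fact~\ref{fact:hk} with $\eps/2$.

For $\mathbb R^3$, we lift the planar instance, in the spirit of~\cite{SS06}. Perturb the points so that the groups are disjoint and no three points are collinear. Make the perturbation so small that solutions transfer in either direction at an additive cost of at most $1$. This is harmless in Lemma~\ref{lem:ultra}, where $\OPT\ge1$.

Keep the singleton at the origin. Let $\Lambda$ exceed the claimed ratio times an upper bound on the planar optimum. For the $i$-th of the other groups, erect vertical segments from its points up to height $i\Lambda$, and join their tops by a horizontal path of segments. The resulting regions are connected and pairwise disjoint. Planar solutions remain feasible. Conversely, a solution shorter than $\Lambda$ stays below height $\Lambda$, so its projection is a planar solution of no greater length.
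\end{proof}

\end{document}
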